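\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ri}{\mathrm i}
\newcommand{\re}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\loc}{\mathfrak V}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathsf D}
\newcommand{\B}{\mathsf B}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{Off-diagonal long-range order and the emergence of\\ infinite conductivity in quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Superfluids and superconductors are recognised in the laboratory by their lack of resistance, and in statistical mechanics by long-range order of a charged observable. It is an old question whether the order forces the lack of resistance. We answer it for the Kubo conductivity of quantum spins and lattice fermions at positive temperature, with arbitrary finite-range interactions that conserve the charge. In three dimensions, off-diagonal long-range order implies that the dc conductivity is infinite. Disorder and glassy order are allowed, and no clustering, ergodicity or hydrodynamic assumption is made. For the XY model and the Heisenberg antiferromagnet in three or more dimensions, we show that the Drude weight is strictly positive at low temperature. In two dimensions, without disorder, algebraic order with exponent $\eta$ of an observable of charge $q$ implies that some homogeneous equilibrium state has Drude weight at least $q^2/(2\pi\beta\eta)$. This is the constant predicted by Nelson and Kosterlitz. The proofs adapt Doyon's Hilbert spaces of extensive observables to states which do not cluster. The central step is a Harnack inequality, derived from the Lieb-Robinson bound, which compares the conductivity at the Euler scale with that at zero wavenumber.
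\end{abstract}

\tableofcontents

\section{Introduction}

Equilibrium statistical mechanics distinguishes phases of matter by their correlations at large distances. Experiments often distinguish them by their response at long times. For an interacting system with reversible dynamics, very little allows one to pass from the first kind of information to the second.

Consider a metal in a weak, constant electric field. Above its transition temperature, the current settles to a value proportional to the field. Below it, the current keeps growing. Since the works of Penrose and Onsager \cite{PO} and of Yang \cite{Yang}, the accepted description of the low-temperature phase is \emph{off-diagonal long-range order} (ODLRO): the amplitude for removing a boson, or a pair of electrons, at one point and restoring it at another does not vanish at large separation. This condition involves a single time. It is not evident why it should prevent the lattice, the impurities and the interactions from degrading a current.

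The relation between condensation and superfluidity is described as unresolved in \cite{LSSY}, and it has been argued that ODLRO alone is not sufficient for superfluidity \cite{Izuyama}. The main model-independent results are those of Sewell \cite{Sewell}, see also \cite{NSZ}. He derived the Meissner effect, flux quantisation and a metastability property of supercurrents from ODLRO, gauge covariance and thermodynamic stability. These arguments do not estimate the conductivity. The usual routes to transport, such as Josephson's relation \cite{Josephson} and spin-wave hydrodynamics \cite{HH}, presuppose a finite phase stiffness or an effective theory of the phase. Formal relations between ODLRO and ground-state transport are discussed in \cite{Hetenyi}. We know of no earlier proof that ODLRO is incompatible with a finite conductivity.

We give such a proof for quantum lattice systems in three dimensions, and we treat the corresponding problem for algebraic order in two dimensions. On a lattice no conserved momentum protects the current, so the effect must come from the order itself.

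\subsection{Long-range order and the Kubo conductivity}

Let $\omega$ be a homogeneous equilibrium state on $\Z^d$ at inverse temperature $\beta$, and let $\psi$ be a local observable of charge $q\neq0$. Let $\sigma(\lambda)$ be the conductivity matrix for a uniform field switched on at the rate $\lambda>0$. The question is whether
\begin{equation}\label{question}
\limsup_{|x|\to\infty}|\omega(\psi_x^*\psi_0)|>0\qquad\text{implies}\qquad \lim_{\lambda\to0}\tr\sigma(\lambda)=\infty .
\end{equation}
The strongest possible divergence is $\sigma(\lambda)\sim\D/\lambda$, where $\D$ is the Drude weight \cite{SWZ}.

There are two obstacles. First, an ordered state has slowly decaying correlations, so the usual spatial sums of current correlations need not converge. Second, the conductivity is defined at wavenumber $k=0$, whereas the fluctuations that could destroy the order have $k\neq0$. The limits of small wavenumber and long time do not commute.

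Our starting point is the approach of Doyon \cite{Doyon} to linearised Euler equations in spin chains. He attaches a Hilbert space $\mathcal H_k$ of extensive observables to each wavenumber, and controls time evolution on it by the Lieb-Robinson bound. Using information from space-like directions, he then shows that correlations at the Euler scale, $k\sim1/t$, are governed by the conserved part of $\mathcal H_0$. His construction needs summable clustering. We replace the covariance by the double commutator of Bogoliubov's inequality, which is summable in every equilibrium state. We also need a quantitative comparison between the Euler scale and $k=0$, and this again comes from space-like directions.

We obtain three results. The first is \eqref{question} for $d=3$ (Theorem \ref{thmain}). It follows from an infrared condition, valid in all dimensions, which links order and conductivity. For the systems considered here, this condition contains the theorem of Mermin, Wagner and Hohenberg \cite{MW,Hohenberg}. It also contains the result of Kapustin and Spodyneiko \cite{KS} that conservation of the dipole moment forbids breaking of the charge symmetry for $d\leq4$. Theirs is the closest rigorous statement known to us. It concerns the case where the total current vanishes identically, while in $d=3$ we cover every system with finite conductivity.

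The second result is that spin transport is ballistic at low temperature in the XY model and the Heisenberg antiferromagnet, for all spins and all $d\geq3$ (Theorem \ref{thxy}). Here the additional input is the infrared bound of Dyson, Lieb and Simon \cite{DLS}.

The third concerns $d=2$ (Theorem \ref{th2d}). McBryan and Spencer \cite{MS}, and for quantum systems Koma and Tasaki \cite{KT}, see also \cite{BFU}, bound correlations by a power law whose exponent is set by the microscopic couplings. We show that the couplings can be replaced by the Drude weight. Algebraic order therefore implies ballistic transport.

Section \ref{secreview} recalls the setting and the known theorems that we use, and Section \ref{secresults} states the results. The Hilbert spaces are constructed in Section \ref{sechilbert}, and the Harnack inequality is proven in Section \ref{secharnack}. Sections \ref{seclro} and \ref{sec2d} contain the proofs for long-range and for algebraic order. Section \ref{secdisc} comments on the scope of the results.

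\section{Review of the algebraic formulation of quantum lattice systems}\label{secreview}

\subsection{Algebraic formulation}

We follow \cite{BR}. Let $B_r=\{x\in\Z^d:|x|\leq r\}$. For finite $X\subset\Z^d$, let $\mathfrak M_X$ be either the matrix algebra of finite-dimensional spins on $X$, or the even part of the fermion algebra with finitely many species per site. To include disorder, let $\Xi$ be a compact metric space of environments, on which $\Z^d$ acts by homeomorphisms. The system is \emph{clean} if $\Xi$ is a point.

The observables supported on $X$ form the algebra $\loc_X=C(\Xi)\otimes\mathfrak M_X$. The union $\loc$ of these is the algebra of local observables, and $\mathfrak U$ is its norm completion. Observables with disjoint supports commute. Translations act by automorphisms $\iota_x$, and we write $a_x=\iota_xa$.

The charge density is a self-adjoint element $n\in\mathfrak M_{\{0\}}$. An observable $a$ has \emph{charge} $q\in\R$ if $\sum_x[n_x,a]=qa$, and is \emph{neutral} if $q=0$. The energy density is a neutral self-adjoint element $h\in\loc$; it includes any chemical potential. The derivation
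\[
La=\sum_x[h_x,a]\qquad(a\in\loc)
\]
generates a strongly continuous group of automorphisms $\tau_t=\re^{\ri tL}$, and $\loc$ is a core for $L$.

We fix $0<\beta<\infty$. We denote by $\K$ the set of translation invariant Kubo-Martin-Schwinger (KMS) states of $\tau$ at inverse temperature $\beta$. It is non-empty and weak$^*$ compact. With disorder, a state includes the average over environments: a measurable covariant family of KMS states, integrated against an invariant probability measure on $\Xi$, is an element of $\K$.

\subsection{Lieb-Robinson bound and KMS states}

Let $\tau^{(r)}$ be the dynamics generated by those $h_x$ that are supported in $B_r$. We use the Lieb-Robinson bound \cite{LR} in the following form, see \cite{NSY1} for spins and \cite{NSY2} for fermions. The interaction has finite range, so any exponential rate in $r$ is available. The constants are uniform in the environment.

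\begin{theorem}\label{thLR}
There is $v>0$ such that, for each $a\in\loc$, some constant $C_a$ satisfies
\[
\|\tau_ta-\tau^{(r)}_ta\|\leq C_a\,\re^{v|t|-3r}\qquad(t\in\R,\ r\geq0).
\]
\end{theorem}

In particular, for $a,b\in\loc$,
\begin{equation}\label{LR}
\|[\tau_ta,b_x]\|\leq C_{ab}\min\{1,\re^{v|t|-3|x|}\}.
\end{equation}
For $\lambda>0$ and $a\in\loc$ we set
\begin{equation}\label{resolvent}
G_\lambda a=\int_0^\infty\re^{-\lambda t}\tau_ta\,\dd t,\qquad\text{so that}\qquad \ri LG_\lambda a=\lambda G_\lambda a-a .
\end{equation}
Replacing $\tau$ by $\tau^{(r)}$ gives a local observable $G^{(r)}_\lambda a$. By Theorem \ref{thLR}, it converges to $G_\lambda a$ exponentially fast in $r$. If $a$ is neutral, then so are $\tau_t^{(r)}a$, $G_\lambda^{(r)}a$ and their limits.

Let $\hat\loc$ be the span of all $\tau_ta$ and $\tau_tG_\lambda a$ with $a\in\loc$. It is stable under $\iota_x$, $\tau_t$, $L$ and the adjoint. For $a,b\in\hat\loc$, the norm $\|[a,b_x]\|$ decays exponentially in $|x|$. By \eqref{LR}, the lattice sums of commutators used below grow at most polynomially in time and converge locally uniformly in time. They may therefore be exchanged with Laplace integrals and with time derivatives.

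The next theorem collects standard facts from \cite[Sect.~5.3]{BR}. Point II is Theorem 5.3.15 there, combined with the core property. Let $\Phi(s,s')=s\log(s/s')$, with $\Phi(0,s')=0$ and $\Phi(s,0)=\infty$ for $s>0$. This function is jointly convex and lower semicontinuous.

\begin{theorem}\label{thKMS}
The following statements hold.
\begin{itemize}
\item[I.] Let $\omega$ be a KMS state, with Gelfand-Naimark-Segal representation $\pi$ and cyclic vector $\Omega$. Then $\tau_t$ is implemented by a unitary group $\re^{\ri t\mathsf L}$ which fixes $\Omega$. The vector $\Omega$ is separating for $\mathcal M=\pi(\mathfrak U)''$, its modular operator is $\re^{-\beta\mathsf L}$, and the centre $\mathfrak Z$ of $\mathcal M$ commutes with $\re^{\ri t\mathsf L}$.
\item[II.] A state $\omega$ is a KMS state if and only if, for all $a\in\loc$,
\begin{equation}\label{EEB}
\beta\,\omega(a^*La)\geq\Phi\big(\omega(a^*a),\omega(aa^*)\big).
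\end{equation}
\end{itemize}
\end{theorem}

For $\omega\in\K$ we omit $\pi$, and extend $\omega$, $\tau_t$ and $\iota_x$ to $\mathcal M$. For $a,b\in\mathcal M$, let $\mu_{a,b}$ be the spectral measure of $\mathsf L$ between $a\Omega$ and $b\Omega$. By Point I, $\omega(a^*b)=\int\dd\mu_{a,b}$ and $\omega(ba^*)=\int\re^{-\beta E}\dd\mu_{a,b}(E)$. The static susceptibility is
\begin{equation}\label{chi}
\chi(b)=\int\frac{1-\re^{-\beta E}}{E}\,\dd\mu_{b,b}(E)\leq\frac\beta2\,\omega(b^*b+bb^*).
\end{equation}
If $t\mapsto\tau_ta$ is norm differentiable, with derivative $\ri La$ at $0$, then
\begin{equation}\label{bog}
\omega([a^*,La])=\int E(1-\re^{-\beta E})\,\dd\mu_{a,a}(E)\geq0,\qquad
|\omega([a^*,b])|^2\leq\chi(b)\,\omega([a^*,La]).
\end{equation}
The second relation is Bogoliubov's inequality. It is the Cauchy-Schwarz inequality for the spectral measures.

\section{Main results}\label{secresults}

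\subsection{Conductivity and Drude weight}

For $e\in\R^d$, the formal sum $X_e=\sum_x(e\cdot x)n_x$ acts on $\hat\loc$ by commutators. The current density along $e$, and its response function in the state $\omega\in\K$, are
\begin{equation}\label{defR}
j_e=\ri[h,X_e]\in\loc,\qquad R_e(t)=\omega\big(\ri[\tau_tj_e,X_e]\big).
\end{equation}
The function $R_e(t)$ is real and is a quadratic form in $e$. We define the real symmetric matrix $\sigma(\lambda)$ by
\begin{equation}\label{defsigma}
e\cdot\sigma(\lambda)e=\int_0^\infty\re^{-\lambda t}R_e(t)\,\dd t\qquad(\lambda>0).
\end{equation}
This is Kubo's formula. If $-\mathcal E\re^{\lambda t}X_e$ is added to the Hamiltonian for $t\leq0$, then \eqref{defsigma} is the coefficient of $\mathcal E$ in the mean of $j_e$ at time $0$. It contains both the paramagnetic and the diamagnetic terms.

By Lemma \ref{lemR} below, $R_e$ is the Fourier transform of a finite positive measure $\nu_e$, the conductivity measure (compare \cite{BP}). Hence
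\begin{equation}\label{poisson}
e\cdot\sigma(\lambda)e=\int\frac{\lambda}{\lambda^2+E^2}\,\dd\nu_e(E).
\end{equation}
It follows that, in the sense of quadratic forms,
\begin{equation}\label{mono}
0\leq\sigma(A\lambda)\leq A\,\sigma(\lambda)\quad(A\geq1),\qquad\qquad \lambda\sigma(\lambda)\downarrow\D\quad(\lambda\downarrow0).
\end{equation}
The limit $\D=\D_\omega$ is the \emph{Drude weight}, and $e\cdot\D e=\nu_e(\{0\})$.

\subsection{Infinite conductivity}

\begin{defi}\label{deforder}
A state $\omega$ has long-range order if there are $\psi\in\loc$ of charge $q\neq0$, and observables $b^{(\ell)}\in\loc$ of norm at most $1$ supported outside $B_\ell$, such that $\limsup_{\ell\to\infty}|\omega(b^{(\ell)}\psi)|>0$.
\end{defi}

ODLRO as in \eqref{question} is the case $b^{(\ell)}=\psi^*_{x_\ell}/\|\psi\|$; the condensate may have any wavenumber. A state with $\omega(\psi)\neq0$ is the case $b^{(\ell)}=1$. The definition also covers glassy order, where only the disorder average of the \emph{modulus} of the correlation stays positive. To see this, multiply $\psi^*_{x_\ell}$ by a continuous function of the environment which approximates the conjugate phase of the correlation.

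\begin{theorem}[Infinite conductivity]\label{thmain}
Let $\omega\in\K$ have long-range order.
\begin{itemize}
\item[I.] In every dimension,
\begin{equation}\label{IR}
\int_{|k|\leq1}\frac{\dd^dk}{|k|\;k\cdot\sigma(|k|)k+|k|^4}<\infty .
\end{equation}
\item[II.] If $d=3$, then
\[
\lim_{\lambda\to0}\tr\sigma(\lambda)=\infty,\qquad\text{and moreover}\qquad\int_0^1\frac{\dd\lambda}{\lambda\,\tr\sigma(\lambda)}<\infty .
\]
\item[III.] If $d=4$, then the polarisability $\lambda^{-1}\tr\sigma(\lambda)$ tends to infinity as $\lambda\to0$.
\end{itemize}
\end{theorem}

If the dynamics and the state have cubic symmetry, then $\sigma(\lambda)$ is a multiple of the identity, and in Point II the conductivity is infinite in every direction. The linear response to a constant field switched on at time $0$ is $\int_0^tR_e(s)\,\dd s$, and \eqref{defsigma} is its Abel mean. Point II thus shows that this current cannot stay bounded for all directions $e$.

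The hypothesis is known to hold at low temperature for the spin models of the next subsection. It also holds, after grouping sites into unit cells, for the lattice fermions with short-range pairing studied by Koma \cite{Koma}.

\subsection{Ballistic transport in quantum spin models}

Consider spins of magnitude $S\in\{\frac12,1,\frac32,\dots\}$, with $S^\pm=S^1\pm\ri S^2$ and
\begin{equation}\label{XXZ}
n=S^3_0,\qquad h=-\sum_{\mu=1}^d\big(S^1_0S^1_{\hat\mu}+S^2_0S^2_{\hat\mu}+\Delta S^3_0S^3_{\hat\mu}\big),\qquad-1\leq\Delta\leq0,
\end{equation}
where $\hat\mu$ are the unit lattice vectors. The case $\Delta=0$ is the XY model, which for $S=\frac12$ describes hard-core bosons at half filling. At $\Delta=-1$, a rotation of one sublattice by $\pi$ about the third axis gives the Heisenberg antiferromagnet. This rotation does not change \eqref{defR}.

\begin{theorem}[Positive Drude weight]\label{thxy}
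Let $d\geq3$, and let $\omega$ be a limit of Gibbs states of \eqref{XXZ} on tori of even side. Let $\rho_0=\lim_{N}|B_N|^{-1}\sum_{x\in B_N}\omega(S^-_xS^+_0)$ be the condensate density. Then
\[
e\cdot\D e\geq\frac{\rho_0^2}{2S^2}\qquad\text{for every unit vector }e .
\]
The right-hand side is strictly positive for all sufficiently large $\beta$.
\end{theorem}

\subsection{Algebraic order in two dimensions}

Here the system is clean, and $\Tr$ is the normalised trace on $\mathfrak U$. Consider self-adjoint $H^{(\ell)}\in\loc$ such that, for each $a\in\loc$, we have $[H^{(\ell)},a]=La$ for all large $\ell$. A \emph{Gibbs limit} is a weak$^*$ limit of the states $\Tr(\re^{-\beta H^{(\ell)}}\,\cdot\,)/\Tr\re^{-\beta H^{(\ell)}}$. Free and periodic boundary conditions, and arbitrary boundary fields, are included.

\begin{theorem}[Nelson-Kosterlitz inequality]\label{th2d}
Let the system be clean, let $d=2$, and let $\psi\in\loc$ have charge $q\neq0$.
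\begin{itemize}
\item[I.] Let $\B$ be a positive definite matrix with $\D_\omega\leq\B$ for all $\omega\in\K$, and let $\eta<q^2/(2\pi\beta\sqrt{\det\B})$. There is $C$ such that every Gibbs limit $\varphi$ satisfies
\[
|\varphi(\psi_x^*\psi_0)|\leq C(1+|x|)^{-\eta}\qquad(x\in\Z^2).
\]
\item[II.] Suppose that $\limsup_{|x|\to\infty}|x|^\eta|\varphi(\psi_x^*\psi_0)|>0$ for some Gibbs limit $\varphi$ and some $\eta>0$. Then there is $\omega\in\K$ with
\[
\|\D_\omega\|\geq\frac{q^2}{2\pi\beta\eta}.
\]
If $\K$ consists of a single state, the same lower bound holds for $\sqrt{\det\D_\omega}$.
\end{itemize}
\end{theorem}

In particular, if all homogeneous equilibrium states have zero Drude weight, then charged correlations decay faster than any power.

\section{Extensive observables without clustering}\label{sechilbert}

Throughout this section we fix $\omega\in\K$.

\subsection{Hilbert spaces $\mathcal H_k$}

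Let $\mathcal V\subset\mathcal M$ be the span of the products $za$ with $z\in\mathfrak Z$ and $a\in\hat\loc$. The central factor will carry the phase of the order parameter. By Theorem \ref{thKMS}.I, we have $\tau_t(za)=z\,\tau_ta$ and $L(za)=z\,La$. Central factors can be pulled out of commutators, so for $a,b\in\mathcal V$ and $k\in\R^d$ we may define
\begin{equation}\label{forms}
\Gamma_k(a,b)=\sum_x\re^{\ri k\cdot x}\,\omega([a^*,b_x]),\qquad\langle a,b\rangle_k=\Gamma_k(a,Lb).
\end{equation}
Write $a^N(k)=|B_N|^{-1/2}\sum_{x\in B_N}\re^{\ri k\cdot x}a_x$. By translation invariance and dominated convergence,
\begin{equation}\label{volume}
\Gamma_k(a,b)=\lim_{N\to\infty}\omega\big([a^N(k)^*,b^N(k)]\big).
\end{equation}
Together with \eqref{bog}, this shows that $\langle\cdot,\cdot\rangle_k$ is positive semi-definite. We write $\|a\|_k^2=\langle a,a\rangle_k$, and let $\mathcal H_k$ be the Hilbert space obtained by quotient and completion. Both forms in \eqref{forms} are invariant under $\tau_t$, which therefore acts unitarily on $\mathcal H_k$. Differentiating the invariance of $\Gamma_k$ term by term gives $\Gamma_k(La,b)=\langle a,b\rangle_k$.

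\begin{lemma}\label{lemH}
Let $a\in\loc$, $b\in\mathcal V$ and $\lambda>0$, and let $\bar a=\lambda G_\lambda a$ be the time average of $a$.
\begin{itemize}
\item[I.] $\displaystyle\|\bar a\|_k^2=\lambda\Real\int_0^\infty\re^{-\lambda t}\langle a,\tau_ta\rangle_k\,\dd t\leq\|a\|_k^2$.
\item[II.] $|\Gamma_k(\bar a,b)-\Gamma_k(a,b)|\leq\lambda^{-1}\|a\|_k\|b\|_k$.
\item[III.] There is an integrable function $s_b:[-\pi,\pi]^d\to[0,\infty]$ such that, whenever $s_b(k)<\infty$,
\[
|\Gamma_k(c,b)|^2\leq\beta\,s_b(k)\,\|c\|_k^2\qquad\text{for all }c\in\mathcal V .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For Point I, unitarity gives
\[
\|\bar a\|_k^2=\lambda^2\int_0^\infty\!\!\int_0^\infty\re^{-\lambda(s+t)}\langle a,\tau_{t-s}a\rangle_k\,\dd s\,\dd t=\frac\lambda2\int_\R\re^{-\lambda|t|}\langle a,\tau_ta\rangle_k\,\dd t .
\]
The inner product is complex conjugated under $t\mapsto-t$, and its modulus is at most $\|a\|_k^2$.

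For Point II, \eqref{resolvent} gives $\bar a-a=\ri\lambda^{-1}L\bar a$. The left-hand side thus equals $\lambda^{-1}|\langle\bar a,b\rangle_k|$, and we use Point I.

For Point III, set
\[
s_b(k)=\liminf_{N\to\infty}\tfrac12\,\omega\big(b^N(k)^*b^N(k)+b^N(k)b^N(k)^*\big).
\]
For each $N$, the integral over $k$ of the expression under the limit is $\frac12(2\pi)^d\omega(b^*b+bb^*)$. Hence $s_b$ is integrable by Fatou's lemma. Now apply \eqref{chi} and \eqref{bog} to $c^N(k)$ and $b^N(k)$, and use \eqref{volume}.
\end{proof}

\subsection{Response at nonzero wavenumber}

For a unit vector $e$ and complex $\kappa$, let $p_\kappa(x)=(\re^{\ri\kappa e\cdot x}-1)/(\ri\kappa)$, with $p_0(x)=e\cdot x$. Define
\begin{equation}\label{Rk}
R_e(t,\kappa)=\sum_{x,y}p_{-\kappa}(x)\,p_\kappa(y)\;\omega\big([n_x,\tau_t[h,n_y]]\big).
\end{equation}

\begin{lemma}\label{lemR}
The function $R_e(t,\kappa)$ is continuous on $\R\times\{|\Imag\kappa|\leq1\}$ and holomorphic in $\kappa$ in the interior. It satisfies $|R_e(t,\kappa)|\leq M\re^{v|t|}$ there, with $M>0$ independent of $e$. Further, $R_e(t,0)=R_e(t)$. For real $\kappa$ it is a positive definite function of $t$, and
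\begin{equation}\label{nn}
\langle n,\tau_tn\rangle_{\kappa e}=\kappa^2R_e(t,\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Only finitely many $y$ contribute to \eqref{Rk}, and $|p_{\pm\kappa}(x)|\leq|x|\re^{|x|}$ in the strip. Regularity and the bound follow from \eqref{LR}. The value at $\kappa=0$ follows from $[h,X_e]=-\ri j_e$.

For real $\kappa$, translation invariance gives
\[
\langle n,\tau_tn\rangle_{\kappa e}=\sum_{x,y}\re^{-\ri\kappa e\cdot x}\,\re^{\ri\kappa e\cdot y}\,\omega\big([n_x,\tau_t[h,n_y]]\big).
\]
We have $\sum_y[h,n_y]=0$, and each $\tau_t[h,n_y]$ is neutral. We may therefore subtract $1$ from each exponential, which gives \eqref{nn}. Positive definiteness for $\kappa\neq0$ follows from unitarity of $\tau_t$ on $\mathcal H_{\kappa e}$. It extends to $\kappa=0$ by continuity.
\end{proof}

Let $\bar n_\lambda=\lambda G_\lambda n$ be the time-averaged charge density. For $k=\kappa e$ with $\kappa>0$ and $b\in\mathcal V$, Lemmas \ref{lemH} and \ref{lemR} give
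\begin{align}
\|\bar n_\lambda\|_k^2&=\lambda\kappa^2\Real\int_0^\infty\re^{-\lambda t}R_e(t,\kappa)\,\dd t,\label{nbar}\\
|\Gamma_k(\bar n_\lambda,b)-\Gamma_k(n,b)|&\leq\sqrt M\,\frac\kappa\lambda\,\|b\|_k .\label{ward}
\end{align}
Thus time averaging reduces the norm of the charge density to a conductivity. At the same time, it hardly changes the action of the charge on other observables, up to times of order $1/\kappa$.

\section{Space-like directions and a Harnack inequality}\label{secharnack}

We must now compare the right-hand side of \eqref{nbar}, for $\kappa$ of order $\lambda$, with $\sigma(\lambda)$. A direct expansion in $\kappa$ would leave an error of order $1/\lambda$ in the conductivity. Positivity reduces this to an error of order $\lambda$ and a constant factor.

With a strict light cone, positivity of a causal response function is known to extend to complex wavenumbers; see \cite{Vladimirov} and, recently, \cite{CLSZ}. The following theorem is a local version of that principle which tolerates the tails of the Lieb-Robinson bound, combined with Harnack's inequality.

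\begin{theorem}\label{thharnack}
Let $R(t,\kappa)$ be continuous on $\R\times\{|\Imag\kappa|\leq1\}$, holomorphic in $\kappa$ in the interior, and bounded in modulus by $M\re^{v|t|}$. Assume that it is positive definite in $t$ for each real $\kappa$. Set
\[
Y(\lambda,\kappa)=\Real\int_0^\infty\re^{-\lambda t}R(t,\kappa)\,\dd t+\frac{2M}{v^2}\lambda .
\]
Then, for $0<\lambda\leq v$ and $|\kappa|\leq\lambda/(4v)$,
\[
\tfrac13\,Y(\lambda,0)\leq Y(\lambda,\kappa)\leq3\,Y(\lambda,0).
\]
\end{theorem}

\begin{proof}
For real $\kappa$, positive definiteness gives $|R(t,\kappa)|\leq R(0,\kappa)\leq M$. The three-lines theorem, applied in each half of the strip, yields
\begin{equation}\label{threelines}
|R(t,\kappa)|\leq M\re^{v|\Imag\kappa||t|}.
\end{equation}

Fix $\kappa_0\in\R$, a real slope $s$ with $|s|\leq1/(2v)$, and $\epsilon>0$. On the strip $0\leq\Real\zeta\leq v$, consider
\[
g(\zeta)=\int_0^\infty\re^{-(\zeta+\epsilon)t}R(t,\kappa_0+\ri s\zeta)\,\dd t .
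\]
In space-time terms, this is a Laplace transform with respect to a tilted time whose level sets are space-like. We have $|\Imag(\kappa_0+\ri s\zeta)|\leq\Real\zeta/(2v)\leq\frac12$. By \eqref{threelines}, the integrand is bounded by $M\exp[-(\epsilon+\frac12\Real\zeta)t]$. Hence $g$ is bounded and continuous on the strip, and holomorphic inside.

On the line $\Real\zeta=0$ the wavenumber $\kappa_0+\ri s\zeta$ is real. Bochner's theorem then expresses $\Real g(\zeta)$ as a Poisson integral of a positive measure, so $\Real g(\zeta)\geq0$. On the line $\Real\zeta=v$ we have $|g(\zeta)|\leq2M/v$. The bounded harmonic function
\[
\Real g(\zeta)+2Mv^{-2}\Real\zeta
\]
is therefore non-negative on the boundary of the strip. By the Phragm\'en-Lindel\"of principle it is non-negative inside.

Take $\zeta=\lambda$ and let $\epsilon\to0$. Since $\kappa_0$ and $s$ are arbitrary, $Y(\lambda,\kappa)\geq0$ for all complex $\kappa$ with $|\Imag\kappa|\leq\lambda/(2v)$. By \eqref{threelines}, $Y(\lambda,\cdot)$ is harmonic in the disc $|\kappa|<\lambda/(2v)$. Harnack's inequality on the concentric disc of half the radius gives the result.
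\end{proof}

\section{Proofs for states with long-range order}\label{seclro}

\subsection{Proof of Theorem \ref{thmain}}

Take $\psi$ and $b^{(\ell)}$ from Definition \ref{deforder}, and pass to a subsequence along which $\omega(b^{(\ell)}\psi)\to m\neq0$. Let $z\in\mathcal M$ be a weak operator limit point of this subsequence. It commutes with every local observable, so $z\in\mathfrak Z$. Set $\phi=z\psi\in\mathcal V$. Then
\begin{equation}\label{overlap}
\Gamma_k(n,\phi)=\sum_x\re^{\ri k\cdot x}\,\omega\big(z[n_{-x},\psi]\big)
\end{equation}
is a trigonometric polynomial in $k$, equal to $qm$ at $k=0$. The function $\|\phi\|_k^2$ is also a trigonometric polynomial, so $\|\phi\|_k\leq C_\phi$ for all $k$.

Let
\[
A=\max\big\{1,\;4v,\;4\sqrt M\,C_\phi/|qm|\big\}.
\]
Choose $0<k_0\leq\min\{1,v/A\}$ such that $|\Gamma_k(n,\phi)|\geq\frac34|qm|$ for $|k|\leq k_0$. For $0<|k|\leq k_0$, write $k=|k|e$ and average over the time scale given by $\lambda=A|k|$. By \eqref{ward},
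\[
|\Gamma_k(\bar n_\lambda,\phi)|\geq\tfrac12|qm| .
\]
We have $\lambda\leq v$ and $|k|\leq\lambda/(4v)$, so Theorem \ref{thharnack} applies to $R_e$. With \eqref{nbar} and \eqref{mono} it gives
\[
\|\bar n_\lambda\|_k^2\leq3\lambda|k|^2\Big(e\cdot\sigma(\lambda)e+\frac{2M}{v^2}\lambda\Big)
\leq3A^2\Big(|k|\;k\cdot\sigma(|k|)k+\frac{2M}{v^2}|k|^4\Big).
\]
Inserting these two bounds in Lemma \ref{lemH}.III, we find
\[
s_\phi(k)\geq\frac{|qm|^2}{12\beta A^2}\;\frac1{|k|\;k\cdot\sigma(|k|)k+2Mv^{-2}|k|^4}\qquad(0<|k|\leq k_0).
\]
The function $s_\phi$ is integrable, and the integrand of \eqref{IR} is bounded for $|k|\geq k_0$. This proves Point I.

Since $k\cdot\sigma k\leq|k|^2\tr\sigma$, polar coordinates in \eqref{IR} give
\begin{equation}\label{radial}
\int_0^1\frac{\lambda^{d-4}\,\dd\lambda}{\tr\sigma(\lambda)+\lambda}<\infty .
\end{equation}
Let $d=3$. By \eqref{mono} and \eqref{radial},
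\[
\frac{\log2}{2(\tr\sigma(\lambda)+\lambda)}\leq\int_\lambda^{2\lambda}\frac{\dd\lambda'}{\lambda'(\tr\sigma(\lambda')+\lambda')}\longrightarrow0\qquad(\lambda\to0).
\]
Hence $\tr\sigma(\lambda)\to\infty$. By \eqref{poisson}, $\tr\sigma$ is then positive and continuous on $(0,1]$, so it is bounded away from zero there. The term $\lambda$ can thus be dropped from the denominator of \eqref{radial}, which proves Point II.

Let $d=4$. The function $\lambda^{-1}\tr\sigma(\lambda)$ is monotone by \eqref{mono}, and \eqref{radial} would fail if it were bounded. This proves Point III. \qed

\subsection{Proof of Theorem \ref{thxy}}

The argument combines the ideas behind Josephson's relation \cite{Josephson} and Mazur's bound \cite{Mazur}. For a finitely supported complex function $f$, write $S^\alpha(f)=\sum_xf(x)S^\alpha_x$ and
\[
f^\sharp(x)=\sum_{|y|=1}\big(f(x)-f(x+y)\big),\qquad\mathcal D(f)=\sum_{x,\mu}|f(x+\hat\mu)-f(x)|^2 .
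\]
Let $\omega_\ell$ be the Gibbs state on the torus of even side $\ell$, and $\chi_\ell$ its susceptibility \eqref{chi}, which is $\beta$ times the Duhamel two-point function. Limits of $\omega_\ell$ belong to $\K$ by Theorem \ref{thKMS}.II.

We use two known consequences of reflection positivity \cite{DLS,KLS,KK}. They are Lemma 4.1, and Theorem 3.2 with the discussion following it, in \cite{BU}, where each bond is counted twice and the axes are labelled differently.
\begin{itemize}
\item[(a)] For every $f$ on the torus, $\chi_\ell(S^1(f^\sharp))\leq\mathcal D(f)$.
\item[(b)] If $d\geq3$ and $\beta$ is large enough, then $\liminf_\ell\ell^{-d}\sum_x\omega_\ell(S^1_xS^1_0)>0$.
\end{itemize}

The function $x\mapsto\omega(S^-_xS^+_0)$ is positive definite, and $\rho_0$ is the mass at the origin of its Fourier measure. That measure is the weak limit of the corresponding measures for $\omega_\ell$. By rotation symmetry, their mass at the origin is $2\ell^{-d}\sum_x\omega_\ell(S^1_xS^1_0)$. The mass of a closed set is upper semicontinuous, so (b) gives $\rho_0>0$ for large $\beta$.

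Next we transfer (a) to infinite volume. Rotation by $\pi$ about the first axis gives $\chi_\ell(S^+(f))=\chi_\ell(S^-(f))$. Rotation about the third axis gives $\chi_\ell(S^1(f))=\chi_\ell(S^2(f))$. The parallelogram identity and (a) then yield $\chi_\ell(S^+(f^\sharp))\leq2\mathcal D(f)$.

For local $b$, the time correlations of $b$ on the tori converge to $\omega(b^*\tau_tb)$, by the Lieb-Robinson bound. Hence the spectral measures converge weakly to $\mu_{b,b}$. The integrand in \eqref{chi} is continuous and non-negative, so $\chi(b)\leq\liminf_\ell\chi_\ell(b)$. Therefore
\begin{equation}\label{IRB}
\chi(S^+(f^\sharp))\leq2\mathcal D(f).
\end{equation}

Let $z$ be a weak operator limit point of $|B_N|^{-1}\sum_{x\in B_N}S^-_x$. It is central and translation invariant. It is normal and satisfies $\Real(\re^{\ri\alpha}z)\leq S$ for all real $\alpha$, so $\|z\|\leq S$. As $z$ commutes with the spectral projections of $\mathsf L$, we have $\chi(zb)\leq S^2\chi(b)$.

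Put $\phi=zS^+_0$, so that $\omega(\phi)=\rho_0$, and let $b=\sum_{|y|=1}(\phi-\phi_y)$. Let $f_N(x)=|B_N|^{-1/2}\re^{\ri k\cdot x}1_{B_N}(x)$ and $\Lambda(k)=2\sum_\mu(1-\cos k_\mu)$. Then
\[
b^N(k)=zS^+(f_N^\sharp),\qquad\mathcal D(f_N)\to\Lambda(k),\qquad\Gamma_k(\,\cdot\,,b)=\Lambda(k)\,\Gamma_k(\,\cdot\,,\phi).
\]
By \eqref{bog}, \eqref{volume} and \eqref{IRB},
\[
\Lambda(k)\,|\Gamma_k(\bar n_\lambda,\phi)|^2\leq2S^2\,\|\bar n_\lambda\|_k^2 .
\]
Set $k=\kappa e$, divide by $\kappa^2$, and let $\kappa\to0$ at fixed $\lambda$. By \eqref{ward} and \eqref{overlap} with $q=1$, the left-hand side tends to $\rho_0^2$. By \eqref{nbar} and dominated convergence, the right-hand side tends to $2S^2\lambda\,e\cdot\sigma(\lambda)e$. Letting $\lambda\to0$ completes the proof. \qed

\section{Proofs for algebraic order}\label{sec2d}

In this section $d=2$ and the system is clean. The method of \cite{MS,KT} conjugates the Hamiltonian by $\exp\sum_yf(y)n_y$ for a slowly varying $f$. As in homogenisation theory, we add a corrector proportional to $\nabla f$. It removes from the current the part which is a time derivative. This is the counterpart of Doyon's description of the conserved charges as the orthogonal complement of the time derivatives \cite{Doyon}.

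We fix a matrix $\B'$ such that $\B'-\D_\omega$ is positive definite for all $\omega\in\K$.

\subsection{Local correctors}

A \emph{corrector} is a real-linear map $\xi\mapsto u_\xi$ from $\R^2$ to the neutral self-adjoint elements of $\loc$. With the formal sum $U_\xi=\sum_x\iota_xu_\xi$, set
\begin{equation}\label{defw}
w(\xi)=-[X_\xi,[X_\xi,h]]-2[U_\xi,[X_\xi,h]]-[U_\xi,[U_\xi,h]] .
\end{equation}
This is a self-adjoint local observable, quadratic in $\xi$.

\begin{lemma}\label{lemcorr}
There is a corrector such that $\omega(w(e))<e\cdot\B'e$ for all $\omega\in\K$ and all unit vectors $e$.
\end{lemma}

\begin{proof}
For self-adjoint $u\in\hat\loc$, define
\[
F_{\omega,e}(u)=R_e(0)-2\ri\,\Gamma_0(u,j_e)+\Gamma_0(u,Lu).
\]
Use $[X_e,h]=\ri j_e$ and translation invariance in the three terms of \eqref{defw}. This gives $\omega(w(e))=F_{\omega,e}(u_e)$ for every corrector.

We first evaluate $F_{\omega,e}$ at $u=G_\lambda j_e$. By \eqref{resolvent}, $Lu=-\ri\lambda u+\ri j_e$. The substitution $x\mapsto-x$ shows that $\Gamma_0(u,u)=0$. Hence $F_{\omega,e}(u)=R_e(0)-\ri\Gamma_0(u,j_e)$. By neutrality $\ri[h_y,X_e]=\iota_yj_e$, so stationarity of $\omega$ gives
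\[
R_e'(t)=-\ri\sum_x(e\cdot x)\,\omega\big([\tau_tj_e,\ri Ln_x]\big)=-\ri\,\Gamma_0(\tau_tj_e,j_e).
\]
Integrating by parts,
\begin{equation}\label{Fres}
F_{\omega,e}(G_\lambda j_e)=R_e(0)+\int_0^\infty\re^{-\lambda t}R_e'(t)\,\dd t=\lambda\,e\cdot\sigma_\omega(\lambda)e .
\end{equation}

The right-hand side equals $\lambda\,\omega(\ri[G_\lambda j_e,X_e])$, so it is continuous in $(\omega,e)$. As $\lambda\downarrow0$ it decreases to $e\cdot\D_\omega e<e\cdot\B'e$. The open sets on which it is smaller than $e\cdot\B'e$ therefore increase and cover the compact space $\K\times\{|e|=1\}$. One of them is the whole space. Fix the corresponding $\lambda$; the inequality then holds with a uniform margin.

Finally take $u_e=G^{(r)}_\lambda j_e$ with $r$ a large integer. For $a\in\loc_{B_r}$ and $b\in\loc_{B_{r'}}$, counting the nonzero commutators gives
\[
|\Gamma_0(a,b)|+|\Gamma_0(a,Lb)|\leq C(1+r+r')^4\|a\|\|b\|,
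\]
uniformly in $\omega$. The increments $G_\lambda^{(r+1)}j_e-G_\lambda^{(r)}j_e$ are exponentially small in $r$, and $L$ is closed. Summing over the increments shows that $F_{\omega,e}(G^{(r)}_\lambda j_e)$ converges to \eqref{Fres} uniformly in $(\omega,e)$. So any sufficiently large $r$ will do.
\end{proof}

We fix this corrector from now on. To a finitely supported vector field $\xi:\Z^2\to\R^2$ we associate
\begin{equation}\label{defW}
W=-\frac12\sum_y\iota_yw(\xi(y)).
\end{equation}

\subsection{Local equilibrium}

The next lemma extends Lemma \ref{lemcorr} to weakly perturbed states. Its proof is a compactness argument of the kind used for one-block estimates \cite{GPV}.

\begin{lemma}\label{lemloceq}
There are $\delta>0$ and $N\in\mathbb N$ with the following property. Let $\sup_y|\xi(y)|\leq\delta$, and let $\varphi'$ be a state which satisfies \eqref{EEB} with $L+[W,\cdot\,]$ in place of $L$. Then, for all $y\in\Z^2$ and $e\in\R^2$,
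\[
\frac1{|B_N|}\sum_{y'\in B_N}\varphi'\big(\iota_{y+y'}w(e)\big)\leq e\cdot\B'e .
\]
\end{lemma}

\begin{proof}
Suppose not. For each $N$, with $\delta=1/N$, there is then a counterexample $W_N,\varphi'_N,y_N,e_N$ with $|e_N|=1$. Let
\[
\omega_N=\frac1{|B_N|}\sum_{y'\in B_N}\varphi'_N\circ\iota_{y_N+y'} .
\]
Along a subsequence, $e_N\to e$ and $\omega_N$ converges to a translation invariant state $\omega$ with $\omega(w(e))\geq e\cdot\B'e$.

For $a\in\loc$ we have $\|[W_N,a_y]\|=O(N^{-2})$, uniformly in $y$. Apply the hypothesis on $\varphi_N'$ to the translates of $a$, average, and use the joint convexity of $\Phi$:
\[
\beta\,\omega_N(a^*La)+O(N^{-2})\geq\Phi\big(\omega_N(a^*a),\omega_N(aa^*)\big).
\]
By lower semicontinuity, $\omega$ satisfies \eqref{EEB}. Thus $\omega\in\K$, which contradicts Lemma \ref{lemcorr}.
\end{proof}

\subsection{The corrected complex rotation}

For $r_0\geq1$ and $x\in\Z^2$, let $\epsilon_y=(r_0+\min\{|y|,|y-x|\})^{-1}$ for $y\in\R^2$. Then
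\begin{equation}\label{eps}
\epsilon_{y'}\leq(1+|y-y'|)\,\epsilon_y,\qquad\sum_{y\in\Z^2}\epsilon_y^3\leq2\sum_{y\in\Z^2}(1+|y|)^{-3}<\infty .
\end{equation}
For an operator $V$ we write $\Real V=\frac12(V+V^*)$.

\begin{lemma}\label{lemrot}
For every $C_0>0$ there are $r_1$ and $C_1$ such that the following holds for all $r_0\geq r_1$ and all $x$. Let $f:\R^2\to\R$ be smooth and compactly supported, with gradient and Hessian bounded at $y$ by $C_0\epsilon_y$ and $C_0\epsilon_y^2$ respectively. Set $\xi=\nabla f$ and
\[
Q_f=\sum_yf(y)n_y,\qquad U_f=\sum_y\iota_yu_{\xi(y)},\qquad g=\re^{U_f}\re^{Q_f},\qquad V=\sum_y(gh_yg^{-1}-h_y).
\]
Then $\|\Real V-W\|\leq C_1$, with $W$ as in \eqref{defW}.
\end{lemma}

\begin{proof}
The sum defining $V$ is finite, as $g$ is local. Constants below depend only on $C_0$, $h$, $n$ and the corrector.

Fix $y$. The charges commute with each other and $h_y$ is neutral. When conjugating $h_y$, we may therefore replace $Q_f$ by the sum of $(f(y')-f(y))n_{y'}$ over the support of $h_y$, which has norm $O(\epsilon_y)$. Hence
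\[
\re^{Q_f}h_y\re^{-Q_f}=h_y+[Q_f,h_y]+\tfrac12[Q_f,[Q_f,h_y]]+O(\epsilon_y^3).
\]
The two commutators are $O(\epsilon_y)$ and $O(\epsilon_y^2)$, and all terms are supported in the support of $h_y$.

Let $a$ be supported there, and expand $\ad_{U_f}^ma$ into nested commutators with the terms of $U_f$ at sites $y_1,\dots,y_m$. The $i$th of these terms must meet the union of the previous supports. That union has at most $Ci$ sites and lies within distance $Ci$ of $y$. So there are at most $C^mm!$ nonzero nested commutators. By \eqref{eps}, the $i$th term has norm at most $C\epsilon_y$ if $i\leq3$, and it has norm at most $C/r_0$ in any case. Thus, with a larger $C$,
\[
\|\ad_{U_f}^ma\|\leq m!\;C^m\,\epsilon_y^{\min\{m,3\}}\,r_0^{-\max\{m-3,0\}}\,\|a\| .
\]
For $r_0\geq2C$, the terms with $m\geq3$ in $\re^{U_f}a\,\re^{-U_f}$ add up to $O(\epsilon_y^3)\|a\|$. Consequently,
\[
gh_yg^{-1}-h_y=[Q_f+U_f,h_y]+\tfrac12[Q_f,[Q_f,h_y]]+[U_f,[Q_f,h_y]]+\tfrac12[U_f,[U_f,h_y]]+O(\epsilon_y^3).
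\]

The first commutator is anti-self-adjoint, so it does not contribute to $\Real V$. The three double commutators involve $f$ only within a bounded distance of $y$. Replacing $f$ there by its first-order Taylor polynomial at $y$ changes them by $O(\epsilon_y^3)$, and turns their sum into $-\frac12\iota_yw(\xi(y))$. Summing over $y$ with \eqref{eps} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th2d}}

For Point I, take $\B'$ equal to $\B$ plus a small positive multiple of the identity, so that
\[
\eta\leq\eta':=\frac{q^2}{2\pi\beta\sqrt{\det\B'}} .
\]
Take the corrector, $\delta$ and $N$ from Lemmas \ref{lemcorr} and \ref{lemloceq}. It suffices to consider large $|x|$.

\medskip\noindent\emph{Choice of $f$.}
Let $|y|_*^2=y\cdot(\B')^{-1}y$. Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. With $\rho=|x|_*/3$ and $\gamma=-\eta'/q$, define
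\[
f_0(y)=\int_{\log|y|_*}^\infty\vartheta(s-\log r_0)\,\vartheta(\log\rho-s)\,\dd s,\qquad f(y)=\gamma\big(f_0(y)-f_0(y-x)\big).
\]
The function $f_0$ is constant for $|y|_*\leq r_0$ and vanishes for $|y|_*\geq\rho$. Its first and second derivatives are $O(|y|^{-1})$ and $O(|y|^{-2})$. So $f$ satisfies the hypothesis of Lemma \ref{lemrot}, with $C_0$ independent of $r_0$ and $x$.

Fix $r_0\geq\max\{r_1,C_0/\delta\}$ so large that $f$ is constant on the support of $\psi_0$ and on that of $\psi_x$, and $U_f$ is supported away from both. From now on, $O(1)$ is uniform in $x$ and in the Gibbs limit. For $a=\psi_x^*\psi_0$ we have
\begin{equation}\label{gain}
gag^{-1}=\re^{q(f(0)-f(x))}a,\qquad q(f(0)-f(x))=-2\eta'\log|x|+O(1).
\end{equation}
The two terms of $f$ have disjoint supports, and $\nabla f_0\cdot\B'\nabla f_0\leq|y|_*^{-2}$. Comparing the sum with an integral, we get for $\xi=\nabla f$
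\begin{equation}\label{cost}
\frac\beta2\sum_y\xi(y)\cdot\B'\xi(y)\leq2\pi\beta\gamma^2\sqrt{\det\B'}\,\log|x|+O(1)=\eta'\log|x|+O(1).
\end{equation}

\medskip\noindent\emph{Trace inequalities.}
Let $H=H^{(\ell)}$. For large $\ell$ we have $gHg^{-1}=H-(Lg)g^{-1}=H+V$. By cyclicity of the trace,
\[
\Tr(\re^{-\beta H}a)=\re^{q(f(0)-f(x))}\,\Tr(\re^{-\beta(H+V)}a).
\]
Every matrix $T$ satisfies $\Tr|\re^T|\leq\Tr\re^{\Real T}$ \cite[Thm IX.3.1]{Bhatia}. With Lemma \ref{lemrot}, this gives
\[
|\Tr(\re^{-\beta(H+V)}a)|\leq\|a\|\,\re^{\beta C_1}\Tr\re^{-\beta(H+W)}\leq\|a\|\,\re^{\beta C_1}\,\re^{-\beta\varphi'_\ell(W)}\,\Tr\re^{-\beta H}.
\]
Here $\varphi'_\ell$ is the Gibbs state of $H+W$, and the last step is the convexity of $s\mapsto\log\Tr\re^{-\beta(H+sW)}$. Along a subsequence, $\varphi'_\ell$ converges to a state $\varphi'$. It satisfies \eqref{EEB} with $L+[W,\cdot\,]$ in place of $L$, because this inequality passes to the limit. By \eqref{gain},
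\begin{equation}\label{almost}
|\varphi(a)|\leq\exp\big[-2\eta'\log|x|-\beta\varphi'(W)+O(1)\big].
\end{equation}

\medskip\noindent\emph{Conclusion.}
For $y'\in B_N$ we have $\|w(\xi(y+y'))-w(\xi(y))\|=O(\epsilon_y^3)$. Hence, by \eqref{eps} and Lemma \ref{lemloceq},
\[
-\beta\varphi'(W)=\frac\beta2\sum_y\frac1{|B_N|}\sum_{y'\in B_N}\varphi'\big(\iota_{y+y'}w(\xi(y+y'))\big)\leq\frac\beta2\sum_y\xi(y)\cdot\B'\xi(y)+O(1).
\]
With \eqref{cost} and \eqref{almost}, we obtain $|\varphi(a)|\leq C|x|^{-\eta'}$. This proves Point I.

For Point II, the function $\omega\mapsto\|\D_\omega\|$ is the decreasing limit of the continuous functions $\|\lambda\sigma_\omega(\lambda)\|$. It therefore attains its maximum $D^*$ on $\K$. If $D^*<q^2/(2\pi\beta\eta)$, apply Point I with $\B=(D^*+\epsilon)\mathbf 1$ and small $\epsilon>0$. This gives decay with an exponent larger than $\eta$, contrary to the hypothesis. If $\K=\{\omega\}$, argue in the same way with $\B=\D_\omega+\epsilon\mathbf 1$. \qed

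\section{Discussion}\label{secdisc}

We have shown that static order of a charged observable is incompatible with normal conduction in two and three dimensions. We close with some comments on what this does and does not say.

\medskip\noindent\emph{1. Transport sets the lower critical dimension.}
The general bound $\sigma(\lambda)\leq M/\lambda$ makes \eqref{IR} fail for $d\leq2$, which is the Mermin-Wagner theorem. A bounded conductivity makes it fail for $d\leq3$, and a bounded polarisability for $d\leq4$. Systems that conserve the dipole moment, where $j_e=0$, are a special case of the last statement.

\medskip\noindent\emph{2. The order need not be uniform.}
The proof only uses a central element correlated with $\psi$. It therefore applies to lattice models with quenched random gauge fields. If such a model has glassy order in three dimensions, its conductivity is infinite, as Fisher, Fisher and Huse proposed for the vortex glass \cite{FFH}. We do not address whether that phase exists.

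\medskip\noindent\emph{3. Positive temperature is necessary.}
For $h=0$ every state is a ground state and the conductivity vanishes. A product state with $\omega(\psi)\neq0$ then has ODLRO. At positive temperature, order must survive thermal fluctuations of the phase, and this is what forces the current response.

\medskip\noindent\emph{4. The constant in two dimensions is the predicted one.}
Nelson and Kosterlitz \cite{NK} give $\eta=q^2/(2\pi\beta\rho_s)$, where $\rho_s$ is the superfluid stiffness. When the normal component has no ballistic transport, one expects $\D=\rho_s\mathbf 1$, and Theorem \ref{th2d}.II would then be an equality. No general converse is possible: free fermions at positive temperature have a Drude weight and no algebraic order.

\medskip\noindent\emph{5. Stronger forms of superfluidity are not claimed.}
For general three-dimensional systems we prove that the conductivity is infinite, and not that the Drude weight is positive. For the latter we needed an infrared bound. Our results concern linear response, and do not give the Meissner effect or the lifetime of a finite current. Continuum gases, unbounded occupation numbers and Coulomb forces lie outside our hypotheses, because we rely on the Lieb-Robinson bound.

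\begin{thebibliography}{99}\small
\bibitem{BFU} C. Benassi, J. Fr\"ohlich and D. Ueltschi, Decay of correlations in 2D quantum systems with continuous symmetry, Ann. Henri Poincar\'e 18 (2017) 2831.
\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{BU} J. E. Bj\"ornberg and D. Ueltschi, Reflection positivity and infrared bounds for quantum spin systems, arXiv:2204.12896.
\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.
\bibitem{BP} J.-B. Bru and W. de Siqueira Pedra, From the 2nd law of thermodynamics to AC-conductivity measures of interacting fermions in disordered media, Math. Models Methods Appl. Sci. 25 (2015) 2587.
\bibitem{CLSZ} P. Creminelli, A. Longo, B. Salehian and A. Zahed, Analyticity and positivity of Green's functions without Lorentz, arXiv:2512.10843.
\bibitem{Doyon} B. Doyon, Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems, Commun. Math. Phys. 391 (2022) 293.
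\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. 18 (1978) 335.
\bibitem{FFH} D. S. Fisher, M. P. A. Fisher and D. A. Huse, Phys. Rev. B 43 (1991) 130.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Commun. Math. Phys. 118 (1988) 31.
\bibitem{HH} B. I. Halperin and P. C. Hohenberg, Hydrodynamic theory of spin waves, Phys. Rev. 188 (1969) 898.
\bibitem{Hetenyi} B. Het\'enyi, Drude weight, Meissner weight, rotational inertia of bosonic superfluids: how are they distinguished?, arXiv:1310.4144.
\bibitem{Hohenberg} P. C. Hohenberg, Phys. Rev. 158 (1967) 383.
\bibitem{Izuyama} T. Izuyama, On the rigorous definition of superfluidity and superconductivity, report, Institute of Physics, College of General Education, University of Tokyo.
\bibitem{Josephson} B. D. Josephson, Phys. Lett. 21 (1966) 608.
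\bibitem{KS} A. Kapustin and L. Spodyneiko, Hohenberg-Mermin-Wagner-type theorems and dipole symmetry, arXiv:2208.09056.
\bibitem{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. 53 (1988) 1019; Phys. Rev. Lett. 61 (1988) 2582.
\bibitem{Koma} T. Koma, Nambu-Goldstone modes for superconducting lattice fermions, arXiv:2201.13135.
\bibitem{KT} T. Koma and H. Tasaki, Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models, Phys. Rev. Lett. 68 (1992) 3248.
\bibitem{KK} K. Kubo and T. Kishi, Existence of long-range order in the XXZ model, Phys. Rev. Lett. 61 (1988) 2585.
\bibitem{LR} E. H. Lieb and D. W. Robinson, Commun. Math. Phys. 28 (1972) 251.
\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, The quantum-mechanical many-body problem: the Bose gas, arXiv:math-ph/0405004.
\bibitem{Mazur} P. Mazur, Physica 43 (1969) 533.
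\bibitem{MS} O. A. McBryan and T. Spencer, Commun. Math. Phys. 53 (1977) 299.
\bibitem{MW} N. D. Mermin and H. Wagner, Phys. Rev. Lett. 17 (1966) 1133.
\bibitem{NSY1} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60 (2019) 061101.
\bibitem{NSY2} B. Nachtergaele, R. Sims and A. Young, Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, Contemp. Math. 717 (2018) 93.
\bibitem{NK} D. R. Nelson and J. M. Kosterlitz, Phys. Rev. Lett. 39 (1977) 1201.
\bibitem{NSZ} H. T. Nieh, G. Su and B.-H. Zhao, Phys. Rev. B 51 (1995) 3760.
\bibitem{PO} O. Penrose and L. Onsager, Phys. Rev. 104 (1956) 576.
\bibitem{SWZ} D. J. Scalapino, S. R. White and S. C. Zhang, Phys. Rev. B 47 (1993) 7995.
\bibitem{Sewell} G. L. Sewell, Off-diagonal long-range order and the Meissner effect, J. Stat. Phys. 61 (1990) 415; Off-diagonal long range order and superconductive electrodynamics, J. Math. Phys. 38 (1997) 2053.
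\bibitem{Vladimirov} V. S. Vladimirov, \emph{Generalized Functions in Mathematical Physics}, Mir, 1979.
\bibitem{Yang} C. N. Yang, Rev. Mod. Phys. 34 (1962) 694.
\end{thebibliography}

\end{document}
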